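\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\pv{\operatorname{p.v.}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\diam{\operatorname{diam}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Hypothesis}{Hypothesis}

\begin{document}
\title{Fractal singularities of analytic vortex sheets.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the singularities that the Birkhoff--Rott equation can form from analytic data. We prove that every periodic curve which is Reifenberg flat with a small constant is the position at time $0$ of a vortex sheet that is analytic for $t<0$ and tends to the flat sheet as $t\to-\infty$. The curve need not be rectifiable. In particular an analytic perturbation of the flat sheet, arbitrarily small in $C^2$, can turn in finite time into a von Koch curve of dimension $d>1$. Its length then diverges like $|t|^{-\nu}$ with $\nu$ close to $d-1$.
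\end{abstract}

\tableofcontents

\section{Introduction}
The interface between two streams of an ideal fluid is subject to the Kelvin--Helmholtz instability, whose growth rate is proportional to the wave number. Moore \cite{Mo} predicted that an analytic vortex sheet develops a point of infinite curvature in finite time, and Krasny \cite{Kr} confirmed this numerically. Interfaces observed in turbulent shear flows are much rougher: they are wrinkled over a wide range of scales and are described by a fractal dimension \cite{SM}.

Analytic sheets exist for a short time by a theorem of Sulem, Sulem, Bardos and Frisch \cite{SSBF}. Duchon and Robert \cite{DR} and Caflisch and Orellana \cite{CO} constructed solutions that lose analyticity. In \cite{DR} the singular position can be any graph whose slope is small in the Wiener algebra. Lebeau \cite{Le} and Wu \cite{Wu} showed that a sheet which is moderately regular on an open time interval is analytic there, and Wu solved the equation with half of the data prescribed in a Sobolev space. In all these constructions the sheet is still a rectifiable curve at the singular time. Self-similar algebraic spirals \cite{SWZ} come from non-analytic data and are countable unions of rectifiable arcs. At the other extreme, Delort \cite{De} obtained global weak solutions for vorticity of one sign, with no information on the set that carries the vorticity. We refer to \cite{BT,LNS} for discussions of the gap between the two theories.

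This leaves a basic question which, to our knowledge, was open: how rough can an analytic sheet become at its first singularity? In particular, must its length stay finite, and must the support of the vorticity stay one-dimensional? The aim of this paper is to answer the last two questions in the negative. More generally, we show that every periodic curve that is nearly flat at each scale occurs as the singular position.

As in \cite{DR,CO,Wu}, we integrate the stable and the unstable parts of the equation in opposite directions of time. The new difficulty is that our solutions are not close to any fixed flat sheet. Each scale changes the tangent angle and the logarithm of the sheet strength only a little, but these changes add up without bound. We control only their gradients, measured at a local length scale which is itself part of the unknown.

\section{The model}
We identify the plane with $\C$ and parametrize the sheet by the circulation $\alpha$. It evolves by the Birkhoff--Rott equation
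\begin{equation}\label{BR}
\partial_t\overline{z}(\alpha,t)=V(\alpha,t):=\frac1{2\pi i}\pv\int_\R\frac{dh}{z(\alpha,t)-z(\alpha+h,t)},
\end{equation}
where the principal value is taken at $0$ and at $\infty$. We impose $z(\alpha+1,t)=z(\alpha,t)+1$. The vorticity is the image of the measure $d\alpha$ under $z(\cdot,t)$, and the velocity at a point $\xi$ is given by
\begin{equation}\label{vel}
\overline{u}(\xi,t)=\frac1{2i}\int_0^1\cot\pi\big(\xi-z(\alpha,t)\big)\,d\alpha .
\end{equation}
For a smooth embedded sheet, $u$ is a weak solution of the incompressible Euler equations. Its jump across the sheet, called the strength, has size $|z_\alpha|^{-1}$. The flat sheet is $z=\alpha$.

Let $\Gamma$ be the image of a continuous injective map $\gamma:\R\to\C$ with $\gamma(x+1)=\gamma(x)+1$, and let $\Omega_\pm$ be the two components of $\C\setminus\Gamma$. We consider two hypotheses. The first is Reifenberg flatness with a constant $\epsilon>0$.

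\begin{Hypothesis}\label{H1}
For every $\xi\in\Gamma$ and every $\rho>0$ there is a unit vector $n$ such that
\[
\{\xi':\ |\xi'-\xi|<\rho,\ \pm(\xi'-\xi)\cdot n>\epsilon\rho\}\subset\Omega_\pm .
\]
\end{Hypothesis}

\begin{Hypothesis}\label{H2}
Hypothesis \ref{H1} holds, and there are $d>1$ and $K\ge1$ such that every arc $J\subset\Gamma$ of diameter at most $1$ satisfies
\[
K^{-1}(\diam J)^d\le\mathcal H^d(J)\le K(\diam J)^d .
\]
\end{Hypothesis}

The standard example is the flat von Koch curve (see \cite{To}). Start from the segments $[j,j+1]$, $j\in\Z$. Repeatedly replace each segment by four segments of equal length that make the angles $0,\theta,-\theta,0$ with it. For small $\theta>0$ the limit curve satisfies Hypothesis \ref{H2} with
\begin{equation}\label{koch}
\epsilon=C\theta,\qquad d=\frac{\ln4}{\ln(2+2\cos\theta)}>1 .
\end{equation}

\section{Main results}
\subsection{Under Hypothesis \ref{H1}}
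\begin{theorem}\label{T1}
There are absolute constants $\epsilon_0,C>0$ with the following property. If $\Gamma$ satisfies Hypothesis \ref{H1} with $\epsilon\le\epsilon_0$, there is a continuous map $z:\R\times(-\infty,0]\to\C$, with $z(\alpha+1,t)=z(\alpha,t)+1$, such that:
\begin{enumerate}
\item[(i)] for $t<0$, $z$ is a $C^1$ solution of \eqref{BR}, and $z(\cdot,t)$ is real analytic and bi-Lipschitz;
\item[(ii)] $z(\alpha,t)-\alpha$ converges in $C^2(\R)$ to a constant as $t\to-\infty$;
\item[(iii)] $z(\cdot,0)$ is a homeomorphism of $\R$ onto $\Gamma$;
\item[(iv)] $u(\cdot,t)\to u(\cdot,0)$ in $L^2_{loc}$ as $t\uparrow0$, and for $t\le0$ and $|h|\le1$,
\begin{equation}\label{holder}
C^{-1}|h|^{1+C\epsilon}\le|z(\alpha+h,t)-z(\alpha,t)|\le C|h|^{1-C\epsilon}.
\end{equation}
\end{enumerate}
\end{theorem}

The proof is organized around the quantity $r=|t|/(2|z_\alpha|^2)$. It is the scale, in the variable $\alpha$, of the wrinkles that are growing at time $t$. Much smaller wrinkles have not yet appeared. Much larger ones are frozen, and locally they have only rotated and stretched the sheet. Since \eqref{BR} is invariant under similarities, the solution is a small perturbation of a flat sheet in each box of width $r$ and duration $|t|$, although this flat sheet changes from box to box. We glue the linear problems of all the boxes together. One real parameter then remains free at each dyadic value of $\alpha$, and we use it to place the corresponding point of the final sheet on $\Gamma$.

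\subsection{Physical interpretation}
In a growing Kelvin--Helmholtz wave, circulation gathers on the slopes of one sign and leaves the slopes of the other sign. This relation survives the superposition of all the scales. For a continuous choice of the argument, our solutions satisfy
\begin{equation}\label{angle}
\big|\ln|z_\alpha|+\arg z_\alpha\big|\le C\epsilon+C\epsilon^2\ln(1/|t|),\qquad -1\le t<0,
\end{equation}
whereas our bound on each of the two terms is of order $\epsilon\ln(1/|t|)$. Thus the distribution of circulation on $\Gamma$ is governed by the way $\Gamma$ winds. By (iv), no kinetic energy concentrates at the singular time.

\subsection{Under Hypothesis \ref{H2}}
Let $L(t)=\int_0^1|z_\alpha|\,d\alpha$ be the length of one period of the sheet.

\begin{theorem}\label{T2}
Assume Hypothesis \ref{H2} with $\epsilon\le\epsilon_0$. For small $|t|$ the solution constructed in Theorem \ref{T1} satisfies $L(t)=|t|^{-\nu(t)}$, with
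\[
(d-1)(1-C\epsilon)-\frac{C_\Gamma}{\ln(1/|t|)}\le\nu(t)\le(d-1)(1+C\epsilon)+\frac{C_\Gamma}{\ln(1/|t|)} .
\]
Here $C$ is absolute and $C_\Gamma$ depends on $\Gamma$.
\end{theorem}

Applying both theorems to the curves \eqref{koch} gives the following.

\begin{corollary}
There is $d_0>1$ such that, for each $d\in(1,d_0)$, there are analytic periodic sheets arbitrarily close in $C^2$ to the flat sheet whose length tends to infinity in finite time. At that time the support of the vorticity is a curve all of whose arcs have Hausdorff dimension $d$.
\end{corollary}

\subsection{Remark: scope of the results}
The constant $\epsilon_0$ is small, so the dimensions obtained are close to $1$. We do not know whether every dimension below $2$ occurs. The data are special: the theorems describe singularities that can form, not those of a typical sheet. Read backwards in time, they show that a positive vorticity supported on a fractal can instantly collapse onto an analytic curve.

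\section{Proofs under Hypothesis \ref{H1}}
\subsection{Notations and proof of Theorem \ref{T1}}
If $z$ solves \eqref{BR}, so do $\overline{z(\alpha,-t)}$ and $\lambda z(\alpha,t/|\lambda|^2)+\xi$ for $\lambda\ne0$. Replacing $\Gamma$ by its mirror image, we therefore work with $t>0$ from now on. The letter $C$ and the symbol $O(\cdot)$ denote absolute constants, and $\delta>0$ is sufficiently small. We write
\[
\Lambda f(\alpha)=\frac1\pi\pv\int_\R\frac{f(\alpha)-f(\alpha+h)}{h^2}\,dh
\]
for the Fourier multiplier $|k|$. We first state four estimates and deduce the theorem from them. They are proved in subsections \ref{s-geo} to \ref{s-app}.

\subsubsection{The equation at the local scale}
Write $z_\alpha=e^w$, $a=\re w$ and $r=te^{-2a}/2$. At a point $(\alpha,t)$ put
\[
\Delta(h)=w(\alpha+h,t)-w(\alpha,t),\qquad Q(h)=\int_0^1e^{\Delta(\sigma h)}d\sigma ,
\]
so that $z(\alpha+h)-z(\alpha)=he^{w}Q$. For an embedded periodic sheet with $w\in C^{1,1/2}$ one has
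\begin{equation}\label{V}
V=-\frac{e^{-w}}{2\pi i}\pv\int\frac{dh}{hQ},\qquad
\partial_\alpha V=\frac{e^{-w}}{2\pi i}\pv\int\frac{e^\Delta-1}{h^2Q^2}\,dh .
\end{equation}
The derivative of \eqref{BR}, namely $\partial_t\overline{e^w}=\partial_\alpha V$, thus reads
\begin{equation}\label{eqw}
t\partial_t\overline w=r\,(i\Lambda w+N),\qquad N=\frac1{\pi i}\int\frac{(e^\Delta-1)Q^{-2}-\Delta}{h^2}\,dh .
\end{equation}
Set $w=(1+i)p+(1-i)q$ with $p,q$ real, and $\mathcal L_\pm=t\partial_t\pm r\Lambda$. Then \eqref{eqw} is the system
\begin{equation}\label{sys}
\mathcal L_+p=\tfrac r2(\re N-\im N),\qquad \mathcal L_-q=\tfrac r2(\re N+\im N).
\end{equation}

We call $w:\R\times(0,\infty)\to\C$ \emph{admissible} if it is locally Lipschitz, $1$-periodic in $\alpha$, and
\[
w(0,2)=0,\qquad r|w_\alpha|\le2\delta,\qquad t|w_t|\le2\delta\quad\text{a.e.}
\]
In that case
\begin{equation}\label{slow}
r(0,2)=1,\qquad |r_\alpha|\le4\delta,\qquad |t\partial_t\ln r-1|\le4\delta .
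\end{equation}
In the four estimates below, $w$ is any admissible function. Given a base point $B=(\beta,s)$, we describe a point $X=(\alpha,t)$ by
\begin{equation}\label{coord}
x=\frac{\alpha-\beta}{r(B)},\qquad\tau=\frac ts,\qquad\Theta=2+|x|+\tau+\tau^{-1}.
\end{equation}

\begin{lemma}\label{geo}
If $r|v_\alpha|\le1$ and $t|v_t|\le1$, then $|v(X)-v(B)|\le C\ln\Theta$. In particular
\[
|w(X)-w(B)|\le C\delta\ln\Theta,\qquad r(X)/r(B)=\tau\,\Theta^{O(\delta)} .
\]
\end{lemma}

Let $I_X=[\alpha-r(X),\alpha+r(X)]$. For continuous $f$ define
\[
|f|_X=\sup_{I_X}|f(\cdot,t)|+r(X)^{1/2}[f(\cdot,t)]_{C^{1/2}(I_X)},\qquad\|f\|=\sup_X|f|_X .
\]
These norms are submultiplicative.

The curve defined by an admissible $w$ may cross itself, so we need a cutoff. Put
\[
M(t)=\inf_{\alpha,h}\ |Q|\,\big(1+|h|/r(\alpha,t)\big)^{1/10}\in[0,1].
\]
This is continuous in $(w,t)$ for locally uniform convergence. Indeed, if $\int_0^1e^wd\alpha\ne0$, the infimum may locally be taken over a fixed compact set. Otherwise $M=0$, and $M$ is always upper semicontinuous. Let $\kappa(t)\in[0,1]$ be a continuous function of $M(t)$, equal to $0$ for $M\le1/4$ and to $1$ for $M\ge1/3$. We define $V$ by the first formula in \eqref{V}, and set $\kappa V=\kappa N=0$ when $\kappa=0$.

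\begin{lemma}\label{nonlin}
One has $\|\kappa rN\|\le C\delta^2$. If $t\le s$ and $|\alpha-\beta|\le3r(B)$, then
\begin{equation}\label{dV}
\kappa(t)\,|V(\alpha,t)-V(\beta,t)|\le C\delta\,e^{-a(B)}\tau^{-1/2}.
\end{equation}
\end{lemma}

The next proposition is the core of the proof.

\begin{proposition}\label{lin}
There are linear operators $S_\pm$, depending on $w$, with the following property. If $f$ is real, continuous and periodic with $\|f\|<\infty$, then $v=S_\pm f$ is real, $C^1$ and periodic, $v(0,2)=0$, and
\[
\mathcal L_\pm v=f,\qquad\|rv_\alpha\|+\|tv_t\|\le C\|f\| .
\]
If $w_j\to w$ and $f_j\to f$ locally uniformly, and the corresponding norms $\|f_j\|$ are bounded, then the solutions converge locally uniformly.
\end{proposition}

\subsubsection{The free parameters}
For $j\ge1$ let $\mathcal D_j$ be the set of odd multiples of $2^{-j}$, and let $\mathcal D=\bigcup_j\mathcal D_j$. For $m\in\mathcal D_j$ put $h_m=2^{-j}$ and
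\begin{align*}
D_mg=g(m)&-\tfrac9{16}\big(g(m-h_m)+g(m+h_m)\big)\\
&+\tfrac1{16}\big(g(m-3h_m)+g(m+3h_m)\big).
\end{align*}
The functional $D_m$ vanishes on affine functions. Dubuc \cite{Du} proved that there is a function $\psi\in C^{1,1/2}(\R)$, supported in $[-3,3]$, such that $\psi(0)=1$, $\psi$ vanishes at the other integers, and $D_m\psi=0$ for all $m\in\mathcal D$. Expansions in such functions are the interpolating wavelets of \cite{Do}. The idea of encoding a curve by one real number per dyadic point appears in \cite{DRS}.

Let $\mathcal Q$ be the set of families $c\in[-\mu,\mu]^{\mathcal D}$ with $c_{m+1}=c_m$, with the product topology. Put
\[
g=\sum_{j\ge1}g_j,\qquad g_j(\alpha)=\sum_{m\in\mathcal D_j}c_mh_m\,\psi\Big(\frac{\alpha-m}{h_m}\Big).
\]
Then $D_mg=c_mh_m$, because the terms of lower level are annihilated by $D_m$ and the terms of higher level vanish on $h_m\Z$.

Let $G(\cdot,y)=e^{-y\Lambda}g$ be the harmonic extension of $g$, and let $\Phi=G_\alpha$. We have $\|g_j\|_\infty\le C\mu2^{-j}$ and $[g_j']_{C^{1/2}}\le C\mu2^{j/2}$. Hence for $k\ge2$,
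\begin{equation}\label{G}
|\nabla^kG|\le C_k\mu\sum_j\min\big(2^{-j}y^{-k},2^{j/2}y^{3/2-k}\big)\le C_k'\mu\,y^{1-k}.
\end{equation}
We take $\mu=\delta/C_0$, with $C_0$ absolute and so large that $y|\nabla\Phi|\le\delta/10$.

\begin{lemma}\label{app}
There is a smooth periodic function $\tilde r$ with
\[
\tilde r/r=1+O(\delta),\qquad t\tilde r_t/r=1+O(\delta),\qquad\tilde r_\alpha=O(\delta),
\]
such that $p_0=\Phi(\alpha,\tilde r(\alpha,t))-\Phi(0,\tilde r(0,2))$ satisfies $\|\mathcal L_+p_0\|\le C\delta^2$. Both $p_0$ and $\mathcal L_+p_0$ depend continuously on $(w,c)$ for locally uniform convergence.
\end{lemma}

\subsubsection{The fixed point}
The admissible functions do not form a convex set, so we use $r$ as an independent variable. Let $\mathcal K$ be the set of locally Lipschitz functions $W(\alpha,y)$ on $\R\times(0,\infty)$, $1$-periodic in $\alpha$, with
\[
W(0,1)=0,\qquad y|W_\alpha|\le\delta,\qquad y|W_y|\le\delta .
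\]
This set is convex and compact for locally uniform convergence. For $W\in\mathcal K$ the relation
\begin{equation}\label{hodo}
t=2y\,e^{2\re W(\alpha,y)}
\end{equation}
defines a locally bi-Lipschitz change of variables $(\alpha,y)\mapsto(\alpha,t)$. By the chain rule $w(\alpha,t)=W(\alpha,y)$ is admissible. It depends continuously on $W$, and $r=y$.

Given $(W,c)\in\mathcal K\times\mathcal Q$, put $f_\pm=\frac12\kappa r(\re N\mp\im N)$ and
\begin{equation}\label{new}
w^*=(1+i)\big(p_0+S_+(f_+-\mathcal L_+p_0)\big)+(1-i)S_-f_- .
\end{equation}
By the preceding estimates,
\begin{equation}\label{split}
w^*=(1+i)p_0+w_1,\qquad r|\partial_\alpha w_1|+t|\partial_tw_1|\le C\delta^2 .
\end{equation}
So $r|w^*_\alpha|$ and $t|w^*_t|$ are at most $\delta/4$. Let $W^*$ be the expression of $w^*$ in the variables $(\alpha,y)$ defined by \eqref{hodo} with the given $W$. Then $W^*\in\mathcal K$.

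The substitution $(\alpha,h)\mapsto(\alpha+h,-h)$ shows that $\int_0^1V\,d\alpha=0$. With \eqref{dV} for $B=(0,2)$ this gives $|\kappa V|\le C\delta t^{-1/2}$ for $t\le2$. We may therefore define, for all $t\ge0$,
\begin{equation}\label{defz}
z(\alpha,t)=\int_0^\alpha e^{w(\beta,2)}d\beta+\int_2^t\kappa(t')\overline{V(\alpha,t')}\,dt' .
\end{equation}
This function is continuous, and $z(\alpha+1,t)-z(\alpha,t)$ is a constant $P=1+O(\delta)$. Fix $\xi_0\in\Gamma$ and put
\[
\zeta(\alpha)=\xi_0+\big(z(\alpha,0)-z(0,0)\big)/P .
\]
Let $d_\Gamma$ be the signed distance to $\Gamma$, positive in $\Omega_+$. Let $c_m^*$ be the point of $[-\mu,\mu]$ nearest to $c_m-d_\Gamma(\zeta(m))$.

By dominated convergence $\kappa N$, $\kappa V$ and $\zeta$ depend continuously on $W$. Hence $(W,c)\mapsto(W^*,c^*)$ is a continuous map of $\mathcal K\times\mathcal Q$ into itself. The Schauder--Tychonoff theorem gives a fixed point, which we keep from now on. For it $w=w^*$. In particular $w$ is $C^1$, $w(\cdot,t)\in C^{1,1/2}$, and \eqref{sys} holds at every time at which $\kappa=1$.

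\subsubsection{Removal of the cutoff}
For $t\ge2$ one has $r\ge1/2$. The oscillation of $w(\cdot,t)$ is then $O(\delta)$, and $M(t)\ge1/2$. Let $t_*\ge0$ be the least number such that $\kappa=1$ on $(t_*,\infty)$. On this interval $\partial_t\overline{e^w}=\partial_\alpha V$, so the chord $\mathcal C(t)=\int_\beta^\alpha e^{w(\cdot,t)}$ has derivative $\overline{V(\alpha,t)-V(\beta,t)}$.

Put $\ell=re^a=te^{-a}/2$. Let $|\alpha-\beta|\le3r(B)$ and $t_*<t'\le t\le s$. Integration of \eqref{dV} gives
\begin{equation}\label{ch1}
|\mathcal C(t)-\mathcal C(t')|\le C\delta\,\tau^{1/2}\ell(B).
\end{equation}
At time $s$ the function $w$ varies by $O(\delta)$ between $\beta$ and $\alpha$. Hence
\begin{equation}\label{ch2}
|\mathcal C(t)-(\alpha-\beta)e^{w(B)}|\le C\delta\,\ell(B).
\end{equation}

We now bound $Q$ from below at a point $(\beta,t)$ with $t>t_*$. If $|h|\le r(\beta,t)$, then $Q=1+O(\delta)$. Otherwise choose $s>t$ with $r(\beta,s)=|h|$. By \eqref{slow}, $s/t\le(|h|/r(\beta,t))^2$. Then \eqref{ch2} gives
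\[
|Q|\ge\tfrac12e^{a(\beta,s)-a(\beta,t)}\ge\tfrac12\big(|h|/r(\beta,t)\big)^{-4\delta}.
\]
Thus $M\ge1/2$ on $(t_*,\infty)$, and the continuity of $M$ forces $t_*=0$.

It follows that the function \eqref{defz} satisfies $z_\alpha=e^w$ and solves \eqref{BR} for all $t>0$. By continuity, \eqref{ch1} and \eqref{ch2} hold down to time $0$, with $\mathcal C(t)=z(\alpha,t)-z(\beta,t)$. Choosing $r(B)=|\alpha-\beta|$ in \eqref{ch2} shows that $\zeta$ is injective.

\subsubsection{Identification of the singular curve}
We first show that, for $m\in\mathcal D$ and $h=h_m$,
\begin{equation}\label{detail}
\frac{2D_m\zeta}{\zeta(m+h)-\zeta(m-h)}=(1+i)c_m+O(\delta^{3/2}).
\end{equation}
Choose $B=(m,s)$ with $r(B)=h$. Let $t=\delta s$ and $|\alpha-m|\le3h$. By Lemmas \ref{geo} and \ref{app}, both $w(\alpha,t)-w(B)$ and $\ln(\tilde r(\alpha,t)/\delta h)$ are $O(\delta\ln\frac1\delta)$. Using \eqref{split}, and Lemma \ref{geo} for $w_1$, we get
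\[
e^{w(\alpha,t)-w(B)}=\text{const}+(1+i)\Phi(\alpha,\delta h)+O(\delta^{3/2}).
\]
Integrate in $\alpha$, and use \eqref{ch1} to pass from time $t$ to time $0$. This gives
\[
e^{-w(B)}z(\alpha,0)=\text{(affine function)}+(1+i)G(\alpha,\delta h)+O(\delta^{3/2}h).
\]
By \eqref{G}, $|G_y(\alpha,y)-G_y(m,y)|\le C\delta\ln(2h/y)$ for $y\le h$. So $G(\alpha,\delta h)-g(\alpha)$ is constant on our interval up to $O(\delta^{3/2}h)$. Therefore
\[
D_mz(\cdot,0)=he^{w(B)}\big((1+i)c_m+O(\delta^{3/2})\big).
\]
By \eqref{ch2}, $z(m+h,0)-z(m-h,0)=2he^{w(B)}(1+O(\delta))$, and \eqref{detail} follows.

Now take $\mu=C_1\epsilon$, that is $\delta=C_0C_1\epsilon$. The absolute constant $C_1$ is chosen large, and then $\epsilon_0$ is chosen small. For a dyadic interval $J=[l,l']$ write $e_J=\zeta(l')-\zeta(l)$. Suppose that $\zeta(l)$ and $\zeta(l')$ lie on $\Gamma$. Let $n_J$ be the vector given by Hypothesis \ref{H1} for the disc of centre $\zeta(l)$ and radius $10|e_J|$. We call $(\xi-\zeta(l))\cdot n_J$ the height of $\xi$. Points of $\Gamma$ in this disc have height at most $10\epsilon|e_J|$ in absolute value, so
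\begin{equation}\label{normal}
n_J=\pm\,ie_J/|e_J|+O(\epsilon).
\end{equation}

We prove by induction on $j$ that $\zeta(2^{-j}\Z)\subset\Gamma$, and that \eqref{normal} holds with the plus sign for intervals of length $2^{-j}$. For $j=0$ this follows from periodicity, if the components $\Omega_\pm$ have been named accordingly. This naming depends only on $\Gamma$ and $\xi_0$.

Let $J$ have length $2^{-j}$ and midpoint $m$. The four points $\zeta(m\pm h_m)$, $\zeta(m\pm3h_m)$ lie on $\Gamma$. By \eqref{ch2} they lie in the disc attached to $J$, and so does $\zeta(m)$. By \eqref{detail} the height of $\zeta(m)$ is
\[
|e_J|\big(c_m/2+O(\epsilon+\delta^{3/2})\big).
\]
With our choice of constants, $c_m=\mu$ implies $\zeta(m)\in\Omega_+$, and $c_m=-\mu$ implies $\zeta(m)\in\Omega_-$. On the other hand $c_m=c_m^*$. So $\zeta(m)\in\Omega_+$ implies $c_m=-\mu$, and $\zeta(m)\in\Omega_-$ implies $c_m=\mu$. The only possibility is $\zeta(m)\in\Gamma$.

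Let $J'$ be one half of $J$, with left endpoint $l''$. By \eqref{ch2}, $e_{J'}=\frac12e_J(1+O(\delta))$. The point $\zeta(l'')+|e_{J'}|n_{J'}$ belongs to $\Omega_+$ and to the disc attached to $J$. If \eqref{normal} held for $J'$ with the minus sign, its height in that disc would be close to $-|e_J|/2$, and it would belong to $\Omega_-$. This completes the induction.

By continuity $\zeta(\R)\subset\Gamma$. The map $\gamma^{-1}\circ\zeta$ is continuous and injective, and it commutes with the unit translation. It is therefore a homeomorphism of $\R$.

\subsubsection{Conclusion}
The function $\xi_0+(z(\alpha,|P|^2t)-z(0,0))/P$ solves \eqref{BR}, has the required periodicity, and equals $\zeta$ at time $0$. After time reversal it is the solution of Theorem \ref{T1}, and (iii) is proved.

For (i) we use the following case of Wu's regularity theorem \cite{Wu}. If a $C^1$ solution of \eqref{BR} on $[t_1,t_2]$ is bi-Lipschitz in $\alpha$ and $\ln z_\alpha$ is uniformly continuous in $\alpha$, both uniformly in $t$, then it is analytic in $\alpha$ for $t_1<t<t_2$. These assumptions hold on compact subintervals of $(0,\infty)$, by periodicity and $M\ge1/2$.

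As $t\to\infty$ one has $|w_\alpha|\le2\delta/r\to0$ uniformly. Both $\int_0^1e^wd\alpha=P$ and $\int_0^1z\,d\alpha$ are constant in time. This gives (ii), and also \eqref{holder} for $t\ge2$.

For $t\le2$ and $0<|h|\le1$, let $s$ be the least time $\ge t$ with $r(\beta,s)\ge|h|$. By \eqref{slow}, $C^{-1}h^2\le s\le C$. By \eqref{ch2}, or directly if $s=t$, the chord $|z(\beta+h,t)-z(\beta,t)|$ is comparable to $|h|e^{a(\beta,s)}$. Lemma \ref{geo} with base point $(0,2)$ now gives \eqref{holder}.

Next, cut the kernel in \eqref{vel} smoothly at distance $\eta$ from its poles. The regular part of $u$ converges locally uniformly as $t\to0$. The squared $L^2$ norm of the singular part over one period is at most
\[
C\int_0^1\!\!\int_\R\ln^+\frac{4\eta}{|z(\alpha,t)-z(\beta,t)|}\,d\beta\,d\alpha .
\]
By \eqref{holder} and \eqref{ch2} this tends to $0$ with $\eta$, uniformly for $0\le t\le2$. This proves (iv).

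Finally $\re w-\im w=2S_-f_-$ and $\|f_-\|\le C\delta^2$. So \eqref{angle} follows from Proposition \ref{lin} and Lemma \ref{geo}, since time reversal changes the sign of $\im w$. \qed

\subsection{Comparison of scales: proof of Lemma \ref{geo}}\label{s-geo}
Let $s'=s(1+|x|)^2$. By \eqref{slow}, $r(\beta,s')\ge|\alpha-\beta|$, and $r(\cdot,s')\ge r(\beta,s')/2$ between $\beta$ and $\alpha$. Along the path
\[
(\beta,s)\to(\beta,s')\to(\alpha,s')\to(\alpha,t)
\]
the function $v$ varies by at most $4\ln(1+|x|)+2+|\ln\tau|$. The last assertion follows from $r(X)/r(B)=\tau e^{-2(a(X)-a(B))}$. \qed

\subsection{Influence of the larger scales: proof of Lemma \ref{nonlin}}
Assume $M(t)\ge1/4$. Fix $X$ and take $r(X)$ as the unit for $\alpha$ and $h$. Put $h_-=\min(1,|h|)$ and $h_+=1+|h|$. By admissibility and Lemma \ref{geo}, on $I_X$ one has
\begin{equation}\label{Qb}
\begin{gathered}
|\Delta|+|e^\Delta-1|+|Q-1|\le C\delta\,h_-h_+^{1/100},\\
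|\partial_\alpha\Delta|+|\partial_\alpha e^\Delta|+|\partial_\alpha Q|\le C\delta\,h_+^{1/100},\qquad |Q|^{-1}\le Ch_+^{1/10}.
\end{gathered}
\end{equation}
The numerator in the definition of $N$ is
\[
A=(e^\Delta-1)(Q^{-2}-1)+(e^\Delta-1-\Delta).
\]
By \eqref{Qb}, $|A|\le C\delta^2h_-^2h_+^{1/2}$ and $|\partial_\alpha A|\le C\delta^2h_-h_+^{1/2}$. So the $C^{1/2}(I_X)$ norm of $A$ is at most $C\delta^2h_-^{3/2}h_+^{1/2}$. This is integrable against $h^{-2}dh$, which proves the first assertion.

For \eqref{dV} we return to the original units. Split the integral defining $V$ at $|h|=R:=r(B)$, as $V=V_1+V_2$. For $\alpha'$ between $\beta$ and $\alpha$, Lemma \ref{geo} gives
\[
H:=1+R/r(\alpha',t)\le C\tau^{-11/10},\qquad e^{-a(\alpha',t)}\le Ce^{-a(B)}\tau^{-1/10}.
\]
In the part $|h|<R$ we may replace $Q^{-1}$ by $Q^{-1}-1$. The part $|h|>R$ may be differentiated as in \eqref{V}. Then \eqref{Qb} gives
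\[
|V_1(\alpha',t)|+R\,|\partial_\alpha V_2(\alpha',t)|\le C\delta\,e^{-a(\alpha',t)}H^{1/4}\le C\delta\,e^{-a(B)}\tau^{-1/2},
\]
and \eqref{dV} follows. \qed

\subsection{The linear problem: proof of Proposition \ref{lin}}
We use the classical method of freezing coefficients.

\subsubsection{One scale}
Let $F(x,\tau)$ be continuous and supported in $[-1,1]\times[1/2,2]$, with $\|F(\cdot,\tau)\|_{C^{1/2}}\le1$. Let $\varphi\in C_c^\infty(\R)$ be even and equal to $1$ on $[-1,1]$, and let $\Pi$ be the Fourier multiplier $\varphi(k)$. Define
\begin{align*}
U_-(\tau)&=-\int_\tau^\infty e^{-(\sigma-\tau)\Lambda}F(\sigma)\,d\sigma,\\
U_+(\tau)&=\int_0^\tau e^{-(\tau-\sigma)\Lambda}F(\sigma)\,d\sigma-\int_0^\infty e^{-(\tau-\sigma)\Lambda}\Pi F(\sigma)\,d\sigma .
\end{align*}
Then $(\partial_\tau\pm\Lambda)U_\pm=F$. The last term sends the low frequencies of the stable part towards $\tau=0$. Without it, the effects of all the small scales on a given large scale would not be summable.

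We claim that
\begin{equation}\label{model}
\|\partial_xU_\pm(\tau)\|_{C^{1/2}[x-1,x+1]}+\|\Lambda U_\pm(\tau)\|_{C^{1/2}[x-1,x+1]}\le\frac{Ce^{-\tau/2}}{(1+|x|)^2}.
\end{equation}
Let first $\tau\le3$, and consider the two integrals that do not contain $\Pi$. After applying $\partial_x$ or $\Lambda$, their Littlewood--Paley block of frequency $2^j\ge1$ is bounded by
\[
C\int2^je^{-2^j|\tau-\sigma|/C}\,2^{-j/2}d\sigma\le C2^{-j/2},
\]
and their low-frequency block is bounded. This is a global $C^{1/2}$ bound. The decay for $|x|\ge3$ holds because, for $0\le y\le3$, the kernels of $\partial_xe^{-y\Lambda}$ and $\Lambda e^{-y\Lambda}$ and their derivatives are $O(x^{-2})$ on $|x|\ge1$.

For the term containing $\Pi$, the relevant multipliers are $\varphi(k)e^{-y|k|}$ with $|y|\le3$, times $k$, $|k|$, $k^2$ or $k|k|$. They have compact support and their second derivatives are bounded measures. So their kernels are $O((1+|x|)^{-2})$.

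For $\tau\ge3$ one has $U_-=0$, and $U_+$ is given by the multipliers $(1-\varphi(k))e^{-y|k|}$ with $y\ge\tau-2$. Their products with the same four factors have $W^{2,1}$ norm at most $Ce^{-\tau/2}$. This proves \eqref{model}.

By interpolation, $\partial_xU_\pm$ and $\Lambda U_\pm$ are continuous, and they depend continuously on $F$ for uniform convergence.

\subsubsection{Summation over the scales}
Fix a smooth $\chi\ge0$, supported in $[-1/2,1/2]$, with integral $1$. In the notation \eqref{coord} put
\[
\chi_B(X)=\chi(x)\chi(\ln\tau),\qquad dB=\frac{d\beta\,ds}{r(B)\,s},
\]
and
\begin{equation}\label{part}
\Sigma(X)=\int\chi_B(X)\,dB,\qquad\tilde r(X)=\int\chi_B(X)\,r(B)\tau\,dB .
\end{equation}
Translate and rescale $\alpha$ and $t$ so that a given point becomes $(0,1)$ and $r=1$ there. By \eqref{slow}, the points $B$ that contribute to \eqref{part} near $[-2,2]\times\{1\}$ lie in a fixed compact set, on which $r(B)=s(1+O(\delta))$. If $r(B)$ were exactly $s$, we would have $\Sigma=1$ and $\tilde r=t$. Since derivatives fall only on smooth factors, in these units
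\begin{equation}\label{smooth}
\Sigma-1=O(\delta),\qquad\tilde r-t=O(\delta)\qquad\text{in }C^3\text{ near }[-2,2]\times\{1\}.
\end{equation}

Let $\|f\|\le1$. For each $B$, the function $F=\chi_Bf/\tau$ of $(x,\tau)$ satisfies the assumptions of the previous paragraph, up to an absolute factor. Put $v_B(X)=U_\pm(x,\tau)$. Since $r(B)\tau=re^{2(a-a(B))}$, we have
\begin{equation}\label{frozen}
\mathcal L_\pm v_B=\chi_Bf\pm\big(1-e^{2(a-a(B))}\big)\,r\Lambda v_B .
\end{equation}
Write $\rho=r(X)/r(B)\le\tau\Theta^{C\delta}$. By \eqref{model} and Lemma \ref{geo},
\begin{align*}
|r\partial_\alpha v_B|_X+|r\Lambda v_B|_X&\le C\rho(1+\rho)^3e^{-\tau/2}(1+|x|)^{-2},\\
\big|1-e^{2(a-a(B))}\big|_X&\le C\delta\,\Theta^{C\delta}\ln\Theta .
\end{align*}
For small $\delta$ the first quantity is at most $Ck(X,B)$, and the product of the two is at most $C\delta\,k(X,B)$, where
\[
k(X,B)=\tau^{1/2}e^{-\tau/4}(1+|x|)^{-3/2}.
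\]
For fixed $s$ put $x'=(\alpha-\beta)/r(\alpha,s)$. Lemma \ref{geo} gives $r(B)=r(\alpha,s)(4+|x'|)^{O(\delta)}$. Hence
\begin{equation}\label{schur}
\int k(X,B)\,dB\le C\int_0^\infty\tau^{1/2}e^{-\tau/4}\frac{d\tau}\tau\int_\R\frac{dx'}{(1+|x'|)^{5/4}}\le C .
\end{equation}

Define
\[
T_\pm f=\int\big(v_B-v_B(0,2)\big)\,dB .
\]
By \eqref{frozen} and \eqref{schur}, $\int(|r\partial_\alpha v_B|_X+|t\partial_tv_B|_X)\,dB\le C$. Integrating along the path of subsection \ref{s-geo}, we see that $\int|v_B(X)-v_B(0,2)|\,dB$ is finite and grows at most logarithmically in $\alpha$. So $T_\pm f$ is well defined and $C^1$, and $\partial_\alpha$, $\partial_t$ and $\Lambda$ may be applied under the integral. Its gradient is periodic and its growth is sublinear, so it is periodic. By \eqref{smooth}, \eqref{frozen} and \eqref{schur},
\[
\mathcal L_\pm T_\pm f=f+E_\pm f,\qquad\|E_\pm f\|\le C\delta\|f\| .
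\]
We take $S_\pm=T_\pm\sum_{n\ge0}(-E_\pm)^n$.

Under the convergence assumed in the proposition, $T_\pm f$ and $E_\pm f$ converge locally uniformly. Indeed the integrands converge, and the tails of \eqref{schur} are small uniformly in $w$ and locally uniformly in $X$. The same then holds for each term of the Neumann series, and therefore for its sum. \qed

\subsection{The approximate solution: proof of Lemma \ref{app}}\label{s-app}
Take $\tilde r$ from \eqref{part}. Its stated properties follow from \eqref{smooth}. We work in the units of \eqref{smooth}, in which the operator $\mathcal L_+$ and the bounds $y^k|\nabla^k\Phi|\le C_k\delta$, $k\ge1$, keep their form. Put
\[
e(\alpha,t)=\Phi(\alpha,\tilde r(\alpha,t))-\Phi(\alpha,t).
\]
By \eqref{smooth}, $e(\cdot,1)$ and $e_t(\cdot,1)$ are $O(\delta^2)$ in $C^2[-2,2]$. On the whole line, Lemma \ref{geo} gives
\[
|e(\alpha,1)|\le\delta\,|\ln\tilde r(\alpha,1)|\le C\delta^2\ln(2+|\alpha|).
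\]
Hence $\Lambda e(\cdot,1)$ and $\mathcal L_+e(\cdot,1)$ are $O(\delta^2)$ in $C^{1/2}[-1,1]$. Since $\Lambda\Phi=-\Phi_y$, we also have
\[
\mathcal L_+[\Phi(\alpha,t)]=(t-r)\Phi_y(\alpha,t),
\]
which at $t=1$ is $O(\delta^2)$ in the same norm. Thus $\|\mathcal L_+p_0\|\le C\delta^2$. The continuity statement holds because $\tilde r$ and $\Phi$ depend continuously on $w$ and $c$, locally in every $C^k$. \qed

\section{Proofs under Hypothesis \ref{H2}}
We prove Theorem \ref{T2}, again with $t>0$. The normalization by $P$ only changes constants. For small $t$, Lemma \ref{geo} gives $r=t^{1+O(\delta)}$ and $\ell=t^{1+O(\delta)}$, uniformly in $\alpha$. By \eqref{slow} we can divide $[0,1]$ into intervals $J_i$, with left endpoints $\alpha_i$, such that
\[
r(\alpha_i,t)\le|J_i|\le3r(\alpha_i,t).
\]
Put $\ell_i=\ell(\alpha_i,t)$. The function $w(\cdot,t)$ varies by $O(\delta)$ on $J_i$, so $L(t)$ is comparable to $\sum_i\ell_i$.

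By \eqref{ch2} at time $0$, with base point $(\alpha_i,t)$, the diameter of $\zeta(J_i)$ is comparable to $\ell_i$. The arcs $\zeta(J_i)$ cover one period of $\Gamma$ and meet only at endpoints. Hypothesis \ref{H2} therefore gives
\[
C_\Gamma^{-1}\le\sum_i\ell_i^d\le C_\Gamma .
\]
Writing $\ell_i=\ell_i^d\,\ell_i^{1-d}$, we obtain
\[
C_\Gamma^{-1}\,t^{-(d-1)(1-C\delta)}\le L(t)\le C_\Gamma\,t^{-(d-1)(1+C\delta)} .
\]
Since $\delta=C_0C_1\epsilon$, the theorem follows. \qed

\end{document}
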